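\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\ent}{\operatorname{ent}}

\title{An $\Omega(\sqrt{\log n})$ integrality gap for the Uniform Sparsest Cut SDP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

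\begin{abstract}
We prove that the Goemans--Linial relaxation of Sparsest Cut has integrality gap $\Omega(\sqrt{\log n})$ even for uniform demands on unweighted graphs of bounded degree. This matches the Arora--Rao--Vazirani upper bound up to a constant factor. For every $n$ we construct an $n$-point metric space of negative type whose average $L_1$ distortion is $\Omega(\sqrt{\log n})$. The construction alternates Cartesian powers with a step that lowers the local dimension of a space while almost exactly preserving an isoperimetric inequality.
\end{abstract}

\section{Introduction}

A semimetric $d$ on a set $X$ is of \emph{negative type} if $d(x,y)=\|J(x)-J(y)\|^2$ for some map $J$ from $X$ to Hilbert space. When $X$ is finite, its \emph{average $L_1$ distortion} is the least $D$ for which some $1$-Lipschitz map $F:X\to L_1$ satisfies
\[
\sum_{x,y\in X}\|F(x)-F(y)\|_1\ge \frac1D\sum_{x,y\in X}d(x,y).
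\]
It is at most the ordinary $L_1$ distortion, and can be much smaller. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $c>0$ such that for every $n\ge2$ some $n$-point metric space of negative type has average $L_1$ distortion at least $c\sqrt{\log n}$.
\end{theorem}

This is optimal by the theorem of Arora, Rao and Vazirani~\cite{ARV}. Khot and Vishnoi~\cite{KV} were the first to show that the ordinary distortion of such spaces is unbounded. Cheeger, Kleiner and Naor~\cite{CKN} obtained the lower bound $(\log n)^{\Omega(1)}$ from the Heisenberg group. The sharp order is now known to be $\sqrt{\log n}$, by the lower bound of Naor and Young~\cite{NY} and the upper bound of Chang, Naor and Ren~\cite{CNR}. The Heisenberg examples have bounded average distortion, however, and Remark~1.1 of~\cite{CKN} leaves the average case open. There the successive lower bounds were $\Omega(\log\log n)$~\cite{DKSV} and $\exp(\Omega(\sqrt{\log\log n}))$~\cite{KM}. The best previous bound known to us is in a recent preprint of OpenAI~\cite{OAI}, which gives $\Omega(\sqrt{\log n}/(\log\log n)^3)$ along a sequence of values of $n$.

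We turn to the algorithmic consequence. For a connected graph $\Gamma$ on $\{1,\dots,n\}$ with edge set $E$, let $e(S)$ count the edges with exactly one endpoint in $S$. The Uniform Sparsest Cut problem and its semidefinite relaxation, due to Goemans and Linial~\cite{Goe,Lin}, have the values
\[
\Phi^*(\Gamma)=\min_{0<|S|<n}\frac{e(S)}{|S|(n-|S|)},\qquad
M^*(\Gamma)=\min_{d}\frac{\sum_{ij\in E}d(i,j)}{\sum_{i<j}d(i,j)},
\]
where $d$ ranges over nonzero semimetrics of negative type. By~\cite{ARV}, $\Phi^*/M^*=O(\sqrt{\log n})$, and this remains true with arbitrary capacities on the edges.

\begin{theorem}\label{thm:gap}
For every $n\ge2$ there is a connected $n$-vertex graph $\Gamma$ of maximum degree $O(1)$ with $\Phi^*(\Gamma)/M^*(\Gamma)\ge c\sqrt{\log n}$, where $c>0$ is universal. Hence the integrality gap of the Goemans--Linial SDP for uniform demands is $\Theta(\sqrt{\log n})$.
\end{theorem}

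Below, $C$ and $c$ are positive universal constants that may change from line to line, and $a\lesssim b$ means $a\le Cb$.

\begin{proof}[Proof of Theorem~\ref{thm:gap} from Theorem~\ref{thm:main}]
We may assume that $n$ is large. Let $m=\lfloor n^{1/5}\rfloor$, and let $d$ be the metric of Theorem~\ref{thm:main} on $\{1,\dots,m\}$. We first use the standard duality (see~\cite{Rab}). Maximize $\sum_S\lambda_S|S|(m-|S|)$ over all $\lambda_S\ge0$ with $\sum_S\lambda_S|\mathbf 1_S(i)-\mathbf 1_S(j)|\le d(i,j)$ for all $i,j$. The value is at most $\e\sum_{i<j}d(i,j)$, where $\e=C/\sqrt{\log m}$. A dual solution consists of weights $w(i,j)\ge0$ with
\[
\sum_{i\in S,\,j\notin S}w(i,j)\ge|S|(m-|S|)\ \text{ for all }S,\qquad \sum_{i<j}w(i,j)d(i,j)\le\e\sum_{i<j}d(i,j).
\]
Both properties survive truncation, so we may assume $w\le m^2$.

Split $n$ vertices into $m$ clusters of size $t$ or $t+1$, where $t=\lfloor n/m\rfloor\ge m^4$. Put a bounded-degree expander on each cluster, and join clusters $i$ and $j$ by $\lceil mw(i,j)\rceil$ edges. Since $t\ge m^4$, we can arrange that the edges between clusters form a matching. Pulling back $d$ gives $M^*\le(m\e+1)/t^2$.

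Given a set $S$ of vertices, let $S'$ be the union of the clusters in which $S$ has a majority. By expansion, $|S\triangle S'|\lesssim e(S)$, and hence $e(S')\lesssim e(S)$. Therefore
\[
|S|(n-|S|)\le\frac{(t+1)^2}{m}e(S')+n|S\triangle S'|\lesssim\frac{t^2}{m}e(S).
\]
So the graph is connected, $\Phi^*\gtrsim m/t^2$, and $\Phi^*/M^*\gtrsim1/(\e+1/m)\gtrsim\sqrt{\log n}$.
\end{proof}

\begin{remark}
Our proof uses no theorem from~\cite{OAI}, but it takes three ideas from that paper. The first is to place many $\ell_1$ ``charts'' over one Euclidean cube, most of them favorable for any given direction. The second is to correct derivatives transverse to a chart by auxiliary Hilbert coordinates of tiny amplitude. The third is to repair triangle inequalities by kernels $e^{-\rho/t}$ that vanish between charts.

In~\cite{OAI} these steps lose powers of $\log M$ for a cube of dimension $M$, and the resulting space has $\exp(\Theta(M\log M))$ points. We develop a version that applies to the cells of an arbitrary space of negative type and loses only a factor $1+o(1)$. It can therefore be iterated. We alternate it with Cartesian powers, using the tensorization method of Bobkov~\cite{Bob} and Bobkov--Houdr\'e~\cite{BH}. Only $M^{o(1)}$ directions are ever refined at once, and this brings the size down to $e^{O(M)}$.
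\end{remark}

\section{The example}\label{sec:ex}

The example is built recursively, and we first describe the class of objects in which the recursion runs. Write $|\cdot|$ for the Euclidean norm. Fix an even smooth probability density $\varphi$ supported in $[-\frac12,\frac12]$, and let $\varphi_b$ be the product density on $\R^b$. Then $\int|\partial_v\varphi_b|\lesssim\sqrt b\,|v|$ and $\int|\nabla\varphi_b|\lesssim b$. Put
\[
I(t)=t(1-t),\qquad \Psi(a,H)=\sqrt{a^2+H^2}-a\qquad(a\in\R,\ H\ge0).
\]
The function $\Psi$ is convex, nonincreasing in $a$ and nondecreasing in $H$. For $0\le a\le\frac14$ and $t\ge1$,
\begin{equation}\label{eq:psi}
t\Psi(a,H)\le\Psi(a,tH),\qquad \min\{H,H^2\}\le2\Psi(\tfrac14,H)\le2\Psi(a,H).
\end{equation}

Let $(V,d)$ be a finite semimetric space of negative type. A \emph{cell} of dimension $b$ and accuracy $\delta\in(0,1)$ is a Borel map $p:[-2,2]^b\to V$ such that
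\begin{equation}\label{eq:cell}
\big|d(p(\theta),p(\theta'))-A(\theta-\theta')\big|\le\delta\quad\text{for all }\theta,\theta'.
\end{equation}
Here $A$ is required to be a seminorm of the form $A(v)=\int|\langle e,v\rangle|\,d\nu(e)$, with $\nu$ a finite measure on the unit sphere, and to satisfy $A(v)\le|v|$. The Euclidean norm is an example.

A \emph{probe} is a triple $\omega=(p,x,\pi)$, where $p$ is a cell, $x\in[-1,1]^b$, and $\pi$ is a probability measure on pairs of points in the image of $p$. If $\pi$ is not specified, it is a point mass on a diagonal pair. Let $\mu_\omega$ be the law of $p(x+\xi)$, where $\xi$ has density $\varphi_b$. For $f:V\to\R$ put
\[
f(\omega)=\int f\,d\mu_\omega,\quad
\nabla f(\omega)=-\int f(p(x+\xi))\nabla\varphi_b(\xi)\,d\xi,\quad
\osc_\omega f=\int|f(y)-f(z)|\,d\pi(y,z).
\]
Thus $\nabla f(\omega)$ is the gradient of $f(\omega)$ with respect to $x$.

\begin{definition}
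A \emph{system} of dimension $b$ and accuracy $\delta$ consists of a space $(V,d)$ as above, a finite family $\cP$ of cells of that dimension and accuracy, a random probe $\omega$ whose cell lies in $\cP$, and a number $\Lambda$. We require that every $f:V\to[0,1]$ satisfy
\begin{equation}\label{eq:B}
\Var f(\omega)\le\E\,\Psi\big(I(f(\omega)),H_\omega(f)\big),\qquad\text{where }H_\omega(f)=\Lambda\big(|\nabla f(\omega)|+\delta\osc_\omega f\big).
\end{equation}
With $\mu=\E\mu_\omega$ and $\Delta=\iint d(x,y)\,d\mu(x)\,d\mu(y)$, we also require $\Lambda,\Delta\ge1/\delta$.

The \emph{quality} of the system is $Q=\Delta/\Lambda$, and its \emph{entropy} is $\cE=\log|\cP|$. It has \emph{depth} $R$ if $1/\delta$ and the diameter of $V$ are at most $e^R$ and every cell takes at most $e^{bR}$ values.
\end{definition}

We may increase $\delta$, or increase $b$ by adding dummy variables, without changing $Q$, $\cE$ or $R$. Since $I(\E u)=\E I(u)+\Var u$, inequality~\eqref{eq:B} is equivalent to
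\begin{equation}\label{eq:B2}
I\big(\E f(\omega)\big)\le\E\sqrt{I(f(\omega))^2+H_\omega(f)^2}.
\end{equation}

\begin{theorem}\label{thm:system}
For every $M\in\N$ there is a system of dimension $O(1)$ with $Q\gtrsim\sqrt M$ and $\cE+R\lesssim M$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:system}]
We may assume that $n$ is large. Take $M=\lfloor c\log n\rfloor$ and discard the points that lie in no cell. Then $|V|\le e^{\cE+bR}$, so $8|V|e^R\le n$ if $c$ is small enough.

Let $f$ be the indicator of a subset of $V$. By~\eqref{eq:B2},
\[
\tfrac12\iint|f(x)-f(y)|\,d\mu\,d\mu\le\E\big[I(f(\omega))+\Lambda|\nabla f(\omega)|+\Lambda\osc_\omega f\big].
\]
We have $I(f(\omega))=\frac12\iint|f(y)-f(z)|\,d\mu_\omega\,d\mu_\omega$ and $|\nabla f(\omega)|\le\int|f(p(x+\xi))-f(p(x))|\,|\nabla\varphi_b(\xi)|\,d\xi$. So the right side is at most the integral of $|f(y)-f(z)|$ against a measure of mass $O(\Lambda)$ that does not depend on $f$. This measure is carried by pairs in a common cell, and such pairs are at distance $O(1)$. Every finite $L_1$ semimetric is a nonnegative combination of cut semimetrics~\cite{DL}. Hence every $F:V\to L_1$ with $\|F(x)-F(y)\|_1\le d(x,y)+1$ satisfies
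\begin{equation}\label{eq:poincare}
\iint\|F(x)-F(y)\|_1\,d\mu\,d\mu\lesssim\Lambda .
\end{equation}

Replace each $v\in V$ by at least $\max\{1,(n-|V|)\mu(v)\}$ copies, with $n$ copies in all, and give distinct copies of $v,v'$ the distance $d(v,v')+1$. This is a metric of negative type. The uniform measure on the copies projects to a measure within total variation distance $|V|/n$ of $\mu$. Passing from one measure to the other changes the average of a $[0,e^R+1]$-valued function of pairs by at most $\frac12$. So the average distance is at least $\Delta/2$.

Given a $1$-Lipschitz map into $L_1$, apply~\eqref{eq:poincare} to its restriction to one copy of each point. The other copies are within distance $1$ of these, so the average distance in the image is $O(\Lambda)$. Thus the average distortion is $\gtrsim Q\gtrsim\sqrt{\log n}$.
\end{proof}

The recursion starts from a circle and gains quality by taking powers.

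\begin{lemma}\label{lem:circle}
For every $\delta\le\frac12$ there is a system of dimension $1$ and accuracy $\delta$.
\end{lemma}

\begin{proof}
The geodesic metric on $\R/\ell\mathbb Z$, where $\ell=\lceil10/\delta\rceil$, is an $L_1$ metric and so has negative type. Let $V$ be a finite $\delta/2$-net, and let $[t]$ be a nearest point of $V$ to $t$. The cells are $\xi\mapsto[t_0+\xi]$ for integers $t_0$. For uniformly random $t$, use the probe with $t_0$ nearest to $t$ and $x=t-t_0$. The function $t\mapsto f(\omega)$ is smooth, and its oscillation is at most $\min\{1,\ell\,\E|\nabla f(\omega)|\}$. By~\eqref{eq:psi} and convexity, \eqref{eq:B} holds with $\Lambda=2\ell$. Also $\Delta\ge\ell/4-2\ge1/\delta$.
\end{proof}

\begin{lemma}\label{lem:power}
Let $\cS$ be a system with parameters $b,\delta,Q,\cE,R$, and let $k<1/\delta$ be a positive integer. There is a system $\cS^k$ of dimension $kb$, accuracy $k\delta$, quality $\sqrt k\,Q$, entropy $k\cE$ and depth $R+\log k$.
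\end{lemma}

\begin{proof}
Give $V^k$ the semimetric $k^{-1/2}\sum_id(x_i,y_i)$. The new cells are products of old cells, and their seminorms satisfy $k^{-1/2}\sum_iA_i(v_i)\le|v|$. Take independent probes $\omega_1,\dots,\omega_k$, and let $\omega$ have the product cell and base point. To sample its pair, choose $i$ uniformly, use $\pi_i$ in coordinate $i$, and use a common point with law $\mu_{\omega_l}$ in each coordinate $l\ne i$. We keep $\Lambda$, while $\Delta$ is multiplied by $\sqrt k$. Only~\eqref{eq:B2} needs proof.

We follow~\cite{Bob,BH}. Let $f_i$ be the function of the $i$th variable obtained by integrating $f$ against $\mu_{\omega_l}$ for all $l\neq i$. For two factors, apply~\eqref{eq:B2} to $\E_{\omega_2}f_1$ and then to $f_2$. Since $H_{\omega_1}$ is a seminorm,
\begin{align*}
I(\E f(\omega))&\le\E_{\omega_1}\sqrt{\Big(\E_{\omega_2}\sqrt{I(f(\omega))^2+H_{\omega_2}(f_2)^2}\Big)^2+\big(\E_{\omega_2}H_{\omega_1}(f_1)\big)^2}\\
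&\le\E\sqrt{I(f(\omega))^2+H_{\omega_1}(f_1)^2+H_{\omega_2}(f_2)^2}.
\end{align*}
This argument works for any seminorms, so it extends to $k$ factors by induction. Finally, $\nabla f(\omega)=(\nabla f_i(\omega_i))_i$ and $\sum_i\osc_{\omega_i}f_i\le k\osc_\omega f$. Hence $(\sum_iH_{\omega_i}(f_i)^2)^{1/2}\le\Lambda(|\nabla f(\omega)|+k\delta\osc_\omega f)$.
\end{proof}

\section{Reducing the dimension}

The $M$th power of a circle has quality of order $\sqrt M$, but its dimension is $M$. Our main technical result lowers the dimension at almost no cost in quality.

\begin{theorem}\label{thm:reduce}
Let $q$ be an integer larger than a suitable universal constant, and put
\[
\eta=1/q,\qquad b=q^3,\qquad L=q^{300}.
\]
Suppose that a system has dimension $L$, accuracy $\delta\le\exp(-3L^4)$, quality $Q$, entropy $\cE$ and depth $R$. Then for every $\delta'\in(0,1)$ there is a system of dimension $b$ and accuracy $\delta'$ whose depth, quality and entropy satisfy
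\[
R'=L^{0.7}R+\log(1/\delta'),\qquad Q'\ge(1-C\eta)Q,\qquad \cE'\le\cE+L^{14}R'.
\]
\end{theorem}

It is important that the entropy cost is additive and that the exponent $0.7$ is less than $1$.

\begin{proof}[Proof of Theorem~\ref{thm:system} from Theorem~\ref{thm:reduce}]
Put $L_i=2^{300i}$, $b_i=2^{3i}$, $\delta_i=\exp(-3L_i^4)$ and $k_i=L_i/b_{i-1}$. Fix a large universal $i_0$. For $i\ge i_0$ we define systems $\cS_i$ of dimension $b_i$ and accuracy $\delta_{i+1}/k_{i+1}$. The first is given by Lemma~\ref{lem:circle}. For $i>i_0$, we obtain $\cS_i$ by applying Theorem~\ref{thm:reduce} with $q=2^i$ to $\cS_{i-1}^{k_i}$.

Let $M_i=k_{i_0+1}\cdots k_i$, with $M_{i_0}=1$. Since $\sum2^{-i}<\infty$, we have $Q_i\gtrsim\sqrt{M_i}$. Also $\log(k_{i+1}/\delta_{i+1})\lesssim\log(k_i/\delta_i)\le R_{i-1}$, so
\[
R_i\le CL_i^{0.7}R_{i-1}\le k_i^{0.8}R_{i-1},
\]
and hence $R_i\lesssim M_i^{0.8}$. Consequently
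\[
\frac{\cE_i}{M_i}\le\frac{\cE_{i-1}}{M_{i-1}}+CL_i^{14}M_i^{-0.2}.
\]
Here $\log L_i$ grows linearly in $i$ and $\log M_i$ grows quadratically. So the last terms are summable, and $\cE_i\lesssim M_i$.

Given $M$, choose $i>i_0$ with $M_{i-1}\le M<M_i$, and let $k=\lfloor M/M_{i-1}\rfloor$. Regard $\cS_{i-1}^k$ as a system of dimension $L_i$ and accuracy $\delta_i$. It has $Q\gtrsim\sqrt M$, $\cE\lesssim M$ and $R\lesssim M^{0.8}$. Apply Theorem~\ref{thm:reduce} to it repeatedly, with $\delta'=\delta_i$ and $q=2^j$. Start with $j=i$, and replace $j$ by $\lceil j/2\rceil$ for as long as the new value exceeds $i_0$. This is allowed because $b_j\le L_{\lceil j/2\rceil}$ and $\delta_i\le\delta_j$.

The final dimension is at most $b_{2i_0}$, and the quality drops by a bounded factor. Each step multiplies the depth by at most $L_j$, and the values of $j$ have sum $O(i)$. So the final depth and the added entropy are both at most $e^{O(i)}M^{0.8}\lesssim M$.
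\end{proof}

Sections~\ref{sec:frames}--\ref{sec:finish} prove Theorem~\ref{thm:reduce}. We fix its notation and the given system, and always assume that $q$ is sufficiently large.

\section{Frames and clipping}\label{sec:frames}

\begin{lemma}\label{lem:frame}
Let $N=L^{12}$. There are linear maps $G_1,\dots,G_N:\R^L\to\R^b$ with $\|G_j\|\le\sqrt L$ and $\frac1N\sum_jG_j^*G_j=\mathrm{Id}$, and a random orthogonal matrix $O$ taking at most $e^{L^3}$ values, such that every unit vector $e\in\R^L$ satisfies:
\begin{enumerate}
\item[(i)] $\big||G_je|-1\big|\le\eta$ for all but $L^{-4}N$ indices $j$;
\item[(ii)] $\max_j|G_jOe|\le1+\eta$ with probability at least $1-\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in\mathbb Z/L\mathbb Z$, let $\Pi_i$ be $\sqrt{L/b}$ times the restriction to the coordinates $i+1,\dots,i+b$. Then $\frac1L\sum_i\Pi_i^*\Pi_i=\mathrm{Id}$. For a uniformly random unit vector $u$, the standard estimate for random projections~\cite{DG} gives
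\begin{equation}\label{eq:JL}
\Pr\big[\big||\Pi_iu|-1\big|>\eta/2\big]\le2e^{-c\eta^2b}\le L^{-20}.
\end{equation}
Let the $G_j$ be the maps $\Pi_iO_l$, where $O_1,\dots,O_{L^{11}}$ are independent Haar orthogonal matrices. For fixed $e$, Hoeffding's inequality shows that (i) holds with $\eta/2$ in place of $\eta$, except with probability $e^{-L^3}$. A union bound over a $1/L$-net of the sphere, of size at most $(3L)^L$, gives a choice for which (i) holds for all $e$.

For (ii), round a Haar orthogonal matrix to a $1/L$-net of the orthogonal group in operator norm, of size at most $(3L)^{L^2}$. Then use~\eqref{eq:JL} and a union bound over $j$.
\end{proof}

Equip $\X=(\R^b)^N$ with
\[
\langle x,y\rangle=\frac1N\sum_j\langle x_j,y_j\rangle,\qquad\|x\|=\frac1N\sum_j|x_j|,\qquad\|x\|_*=\max_j|x_j|.
\]
For each value of $O$ define $U:\R^L\to\X$ by $U\theta=(G_jO\theta)_j$. Then
\begin{equation}\label{eq:U}
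U^*U=\mathrm{Id},\qquad(1-2\eta)|\theta|\le\|U\theta\|\le|\theta|,\qquad|U^*x|\le\sqrt L\,\|x\|.
\end{equation}
The norm $\|Uw\|_*$ can be much larger than $|w|$. The next lemma clips the large blocks by a polynomial of degree well below $L$.

\begin{lemma}\label{lem:clip}
Let $D=q^{202}$. There is an odd polynomial $P$ of degree at most $D$, whose coefficients have absolute sum at most $e^{CD}$, with the following property. Let $\psi:\X\to\X$ apply the polynomial map $y\mapsto P(|y|)y/|y|$ to each block. Then for $|w|\le1+\eta$,
\[
\|\psi(Uw)\|_*\le\min\{1,\sqrt L\,|w|\}+5\eta,\qquad|w-U^*\psi(Uw)|\le2\eta/\sqrt L.
\]
\end{lemma}

\begin{proof}
Choose an odd smooth $\chi$ with $\chi(t)=t$ for $|t|\le1+3\eta$, with $|\chi(t)|\le\min\{|t|,1+4\eta\}$, and with $|\chi'''|\lesssim\eta^{-2}$. By Jackson's theorem~\cite{Jac}, some polynomial of degree at most $D$ is within $C(a/D)^3\|\chi'''\|_\infty$ of $\chi$ on $[-a,a]$. For $a=2\sqrt L$ this error is at most $\eta/\sqrt L$. Let $P$ be the odd part of that polynomial. It is bounded by $2$ on $[-1,1]$, so expanding in Chebyshev polynomials bounds its coefficients.

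The first inequality is immediate. By Lemma~\ref{lem:frame}(i), all but an $L^{-4}$ fraction of the blocks of $Uw-\psi(Uw)$ have length at most $\eta/\sqrt L$. The others have length $O(\sqrt L)$. The second inequality follows because $U^*$ is a contraction for the inner product norm.
\end{proof}

\section{Extending the metric to charts}\label{sec:charts}

Let $m=L^4$, $s_0=e^{-2m}$ and $s_1=e^{-m}$, and let $\lambda_0$ be the probability measure $ds/(ms)$ on $[s_0,s_1]$. For a large universal constant $C_1$, put
\[
B=e^{C_1DR},\qquad\kappa=B^{-4},\qquad\tau=\kappa^2.
\]
Since $R\ge3m$, we have $\kappa<s_0$ and $B^2\kappa\le\eta s_1$.

For $x\in\X$ write $\theta_x=U^*x$ and $r_x=x-U\theta_x$. For each cell $p\in\cP$ and each value of $O$, take a separate copy of the convex set
\[
\big\{x\in\X:\ \theta_x\in[-\tfrac74,\tfrac74]^L,\ \|r_x\|\le\tau\big\}.
\]
We call it a \emph{chart over $p$}, and for its points we put $\bar x=p(\theta_x)$. Let $Y$ be the disjoint union of $V$ and all charts. Set $\rho(x,y)=\|x-y\|$ if $x,y$ are in the same chart, and $\rho(x,y)=\infty$ for all other pairs of distinct points. Also set $\rho(x,x)=0$. Then $\rho$ satisfies the triangle inequality.

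\begin{proposition}\label{prop:metric}
There are a semimetric $d'$ of negative type on $Y$ and a number $\gamma\in[1,1+C\eta]$ such that:
\begin{enumerate}
\item[(a)] $d\le d'\le d+L^{-3}$ on $V\times V$, and $d'(x,\bar x)\le L^{-3}$ for every chart point $x$;
\item[(b)] $|d'(x,y)-\gamma\rho(x,y)|\le\rho(x,y)^2/\tau$ whenever $x,y$ are in the same chart.
\end{enumerate}
\end{proposition}

We construct $d'$ in three steps, and prove the triangle inequality in Section~\ref{sec:triangle}.

\subsection*{Smoothing}
Choose a finite-dimensional Hilbert space $\cH$ and $J:V\to\cH$ with $\|J(v)-J(v')\|^2=d(v,v')$ and $\|J(v)\|\le e^{R/2}$. Fix $s\in[s_0,s_1]$. To each $x\in Y$ associate a random point $\mathbf x\in V$ as follows. If $x\in V$, then $\mathbf x=x$. If $x$ is in a chart over $p$, then $\mathbf x=p(\theta_x+s\xi)$, where $\xi$ has density $\varphi_L$. Let $J_s(x)=\E J(\mathbf x)$. With all random points independent, and primes denoting independent copies,
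\begin{equation}\label{eq:K}
K_s(x,z):=\|J_s(x)-J_s(z)\|^2=\E d(\mathbf x,\mathbf z)-\tfrac12\E d(\mathbf x,\mathbf x')-\tfrac12\E d(\mathbf z,\mathbf z').
\end{equation}
On a chart, $J_s(x)$ is a smooth function of $\theta_x$, which we write as $J_s(\theta)$. By~\eqref{eq:cell}, $d(\mathbf x,\bar x)\le\sqrt L\,s$. Subtracting $J(\bar x)$ and differentiating the density gives
\begin{equation}\label{eq:Jbounds}
\|J_s(x)-J(\bar x)\|^2\le\sqrt L\,s,\qquad\|J_s'(\theta)\|_{\rm op}^2\lesssim L^{3/2}/s.
\end{equation}
For $u\in\cH$ put $w(\theta,u)=\nabla_\theta\|J_s(\theta)-u\|^2=2J_s'(\theta)^*(J_s(\theta)-u)$. We claim that
\begin{equation}\label{eq:w}
|w(\theta,J_s(z))|\le1+\eta\qquad\text{for all }z\in Y.
\end{equation}
Indeed, $g(\theta)=\E d(p(\theta),\mathbf z)$ satisfies $|g(\theta)-g(\theta')|\le|\theta-\theta'|+\delta$. It is therefore within $\delta$ of the $1$-Lipschitz function $\inf_{\theta'}(g(\theta')+|\theta-\theta'|)$. So the first term on the right of~\eqref{eq:K} has gradient at most $1+C\sqrt L\,\delta/s$ in $\theta_x$. The second term is a constant plus the smoothing of the error in~\eqref{eq:cell}, so its gradient is at most $C\sqrt L\,\delta/s$. The third does not depend on $x$. This proves~\eqref{eq:w}.

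\subsection*{The transverse correction}
For $u\in\cH$ let $\beta(u)=\bigoplus_{i=0}^Du^{\otimes i}\in\bigoplus_{i=0}^D\cH^{\otimes i}$. On each chart, $\psi(Uw(\theta,u))$ is a polynomial in $u$ of degree at most $D$. Hence there are linear maps $T(\theta):\X\to\bigoplus_{i=0}^D\cH^{\otimes i}$ with
\begin{equation}\label{eq:T}
\langle T(\theta)r,\beta(u)\rangle=\langle r,\psi(Uw(\theta,u))\rangle .
\end{equation}
We can take $T$ and its first derivative to be bounded by $e^{CDR}$. To see this, note that $J_s$ and its first two derivatives are bounded by $e^{CR}$. So each coordinate of $Uw(\theta,u)$ is an affine function of $u$ whose constant and linear parts are bounded by $e^{CR}$, together with their $\theta$-derivatives. Each coordinate of $\psi(Uw)$ is a linear combination of products of at most $D$ such functions, with coefficients of absolute sum at most $e^{CD}b^D$. Expanding each product into at most $2^D$ elementary tensors gives the bound, with no dependence on $\dim\cH$.

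Put $\beta_x=\beta(J_s(x))$ for $x\in Y$. Put $\alpha_x=T(\theta_x)r_x$ on charts and $\alpha_x=0$ on $V$. If $C_1$ is large enough, the bounds above and~\eqref{eq:U} give, for all $x,y\in Y$,
\begin{equation}\label{eq:ab}
\begin{gathered}
\|J_s(x)-J_s(y)\|\le\|\beta_x-\beta_y\|\le B\min\{\rho(x,y),1\},\\
\|\alpha_x-\alpha_y\|\le B\min\{\rho(x,y),\tau\}.
\end{gathered}
\end{equation}
For $x,y$ in the same chart they also give
\begin{equation}\label{eq:taylor}
\begin{gathered}
\|J_s(x)-J_s(y)-J_s'(\theta_y)(\theta_x-\theta_y)\|\le B\rho(x,y)^2,\\
\|\alpha_x-\alpha_y-T(\theta_y)(r_x-r_y)\|\le B\tau\rho(x,y).
\end{gathered}
\end{equation}
Define the squared Hilbertian distance
\begin{align}
\widetilde K_s(x,z)&=K_s(x,z)+\Big\|\sqrt\kappa\,(\beta_x-\beta_z)-\frac{\alpha_x-\alpha_z}{2\sqrt\kappa}\Big\|^2\notag\\
&=K_s(x,z)+X_s(x,z)+\kappa\|\beta_x-\beta_z\|^2+\frac{\|\alpha_x-\alpha_z\|^2}{4\kappa},\label{eq:Ktilde}
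\end{align}
where $X_s(x,z)=-\langle\alpha_x-\alpha_z,\beta_x-\beta_z\rangle$.

\subsection*{The repair}
For a universal constant $C_0$ to be chosen in Section~\ref{sec:triangle}, let
\[
\lambda=(1+C_0\eta)\lambda_0+C_0\eta\cdot(\text{the sum of the unit point masses at }\tau,\kappa,s_0,s_1).
\]
Let $\gamma=1+5C_0\eta$ be its total mass. For $a\in[0,\infty]$ put $h(a)=\int t(1-e^{-a/t})\,d\lambda(t)$, and define
\[
d'(x,z)=\int\widetilde K_s(x,z)\,d\lambda_0(s)+h(\rho(x,z)).
\]
On a chart, $\rho$ is a sum of Euclidean distances, hence a squared Hilbertian distance. By Schoenberg's theorem~\cite{Sch}, $e^{-\rho/t}$ is a positive semidefinite kernel there. It is block diagonal on $Y$, so it is positive semidefinite on $Y$. Thus $h(\rho)$ and $d'$ are squared Hilbertian distances.

By~\eqref{eq:ab} we have $0\le\widetilde K_s-K_s\le s_1$, and also $h\le2s_1$. Together with~\eqref{eq:Jbounds} this gives (a). Within a chart, \eqref{eq:ab} gives $0\le\widetilde K_s\le\rho^2/\tau$, while $0\le\gamma\rho-h(\rho)\le\rho^2/\tau$. This gives (b).

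\section{Controlling the triangle inequality}\label{sec:triangle}

Fix distinct $x,y,z\in Y$. For a symmetric kernel $K$ write $\df K=K(x,z)-K(x,y)-K(y,z)$. We must show that $\df d'\le0$. By symmetry, assume $a_1:=\rho(x,y)\le a_2:=\rho(y,z)$. Put
\[
S=\int t(1-e^{-a_1/t})(1-e^{-a_2/t})\,d\lambda_0(t),\qquad W_t=\frac\eta t\min\{a_1,t\}\min\{a_2,t\},
\]
and $W=W_\tau+W_\kappa+W_{s_0}+W_{s_1}$. Since $h$ is increasing,
\[
-\df h(\rho)\ge h(a_1)+h(a_2)-h(a_1+a_2)\ge(1+C_0\eta)S+\tfrac14C_0W.
\]
The kernels $\widetilde K_s$ do not involve $C_0$. So it suffices to bound $\int\df\widetilde K_s\,d\lambda_0$ by $(1+C\eta)S+CW$ and then take $C_0=4C$.

The defect of a kernel $\langle u_x-u_z,v_x-v_z\rangle$ is
\begin{equation}\label{eq:bilinear}
\langle u_x-u_y,v_y-v_z\rangle+\langle u_y-u_z,v_x-v_y\rangle .
\end{equation}
By~\eqref{eq:ab} and $B^2\kappa\le\eta s_1$, the last two terms of~\eqref{eq:Ktilde} have defects at most $2W_{s_1}$ and $W_\tau$ respectively. It remains to prove
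\begin{equation}\label{eq:goal}
\int\df(K_s+X_s)\,d\lambda_0(s)\le(1+C\eta)S+CW.
\end{equation}

We first note that \eqref{eq:goal} holds if $a_1<\infty$, $W\ge\eta a_1$, and for all $s$
\begin{equation}\label{eq:crude}
\df(K_s+X_s)\le(1+C\eta)\,a_1\min\Big\{1,\frac{L^3s}{a_1},\frac{L^3a_2}{s}\Big\}+CW.
\end{equation}
Indeed, the minimum is at most $\eta$ outside $[\eta a_1/L^3,\,L^3a_2/\eta]$. The $\lambda_0$-measure of this interval exceeds that of the possibly empty interval $\mathcal I=[a_1/\eta,\,\eta a_2]$ by at most $2m^{-1}\log(L^3/\eta^2)\le\eta$. So the minimum has average at most $\lambda_0(\mathcal I)+2\eta$. On the other hand, $S\ge(1-\eta)^2a_1\lambda_0(\mathcal I)$.

\medskip\noindent\textbf{Case 1: $a_2\le\kappa$.}
By~\eqref{eq:ab} and~\eqref{eq:bilinear}, $\df(K_s+X_s)\le4B^2a_1a_2\le4W_\kappa$.

\medskip\noindent\textbf{Case 2: $a_1<\kappa<a_2$.}
Here $x,y$ lie in one chart and $W_\kappa=\eta a_1$. Let $w=w(\theta_y,J_s(z))$. Substitute~\eqref{eq:taylor} in~\eqref{eq:bilinear}, and use~\eqref{eq:T} together with $w(\theta_y,J_s(y))=0$ and $\psi(0)=0$. This gives
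\begin{align*}
\df K_s&=\langle w,\theta_x-\theta_y\rangle+O(B^2a_1^2),\\
\df X_s&=\langle r_x-r_y,\psi(Uw)\rangle+O(B^2\tau a_1).
\end{align*}
Both errors are $O(\eta a_1)$. Since $r_x-r_y=x-y-U(\theta_x-\theta_y)$, the main terms add up to
\[
\langle x-y,\psi(Uw)\rangle+\langle\theta_x-\theta_y,\,w-U^*\psi(Uw)\rangle\le a_1\min\{1,\sqrt L\,|w|\}+7\eta a_1,
\]
by~\eqref{eq:U}, \eqref{eq:w} and Lemma~\ref{lem:clip}. If $a_2<\infty$, then \eqref{eq:Jbounds} and~\eqref{eq:U} give $|w|\lesssim L^{3/2}|\theta_y-\theta_z|/s\le L^2a_2/s$, so $\sqrt L\,|w|\le L^3a_2/s$. Also $s>a_1$. Thus \eqref{eq:crude} holds, and so does~\eqref{eq:goal}.

\medskip\noindent\textbf{Case 3: $a_1\ge\kappa$.}
Now $|\df X_s|\le2B^2\tau\le2W_\kappa$, so only $K_s$ matters. Since $2\tau\le\eta\kappa$, it follows from~\eqref{eq:U} that
\begin{equation}\label{eq:theta}
|\theta_x-\theta_y|\le(1+C\eta)a_1\ \text{ if }a_1<\infty,\qquad|\theta_y-\theta_z|\le(1+C\eta)a_2\ \text{ if }a_2<\infty.
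\end{equation}
By~\eqref{eq:K},
\begin{equation}\label{eq:defK}
\df K_s=\E d(\mathbf x,\mathbf z)-\E d(\mathbf x,\mathbf y)-\E d(\mathbf y,\mathbf z)+\E d(\mathbf y,\mathbf y').
\end{equation}
We have three bounds:
\begin{equation}\label{eq:three}
\df K_s\le L^3s,\qquad\df K_s\le(1+C\eta)a_1,\qquad\df K_s\le L^3a_1a_2/s.
\end{equation}
The first follows from~\eqref{eq:defK} and the triangle inequality for $d$. The second follows from $\df K_s\le K_s(x,z)-K_s(y,z)$, \eqref{eq:w} and~\eqref{eq:theta}. The third follows from~\eqref{eq:Jbounds}, \eqref{eq:bilinear} and~\eqref{eq:theta}.

If $a_1\ge s_1$, the first bound averages to at most $L^3s_1/m\le W_{s_1}$. If $a_2\le s_0$, the third averages to at most $L^3a_1a_2/(ms_0)\le W_{s_0}$. If $[a_1,a_2]$ contains $s_0$ or $s_1$, then $W\ge\eta a_1$ and \eqref{eq:three} gives~\eqref{eq:crude}.

There remains the range $s_0\le a_1\le a_2\le s_1$, in which $x,y,z$ lie in one chart. Here we need the sharp constant. For $t,t',c\ge0$ define
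\begin{align*}
g(t,t';c)&=(t+t'-c)_+-(t-c)_+-(t'-c)_+\ \ge0,\\
\ent(t,t')&=(t+t')\log(t+t')-t\log t-t'\log t'.
\end{align*}
The function $\ent$ is concave, homogeneous of degree one and nondecreasing in each variable. Direct integration gives
\begin{equation}\label{eq:ent}
\int_0^\infty g(t,t';c)\,\frac{dc}{c}=\ent(t,t')=\int_0^\infty(1-e^{-t/c})(1-e^{-t'/c})\,dc .
\end{equation}
Let $A$ and $\nu$ belong to the cell below the chart. Put $v=\theta_x-\theta_y$ and $v'=\theta_y-\theta_z$, and let $\zeta$ be the difference of two independent vectors with density $\varphi_L$. Replacing $d$ by $A$ in~\eqref{eq:defK} costs at most $4\delta$. Since $\zeta$ is symmetric and $\frac12(|t+c|+|t-c|)=|c|+(|t|-|c|)_+$, we obtain
\[
\df K_s\le4\delta+\E\int g\big(|\langle e,v\rangle|,|\langle e,v'\rangle|;\,s|\langle e,\zeta\rangle|\big)\,d\nu(e).
\]
Average over $s$ and extend the integral to all $s>0$. By~\eqref{eq:ent}, Jensen's inequality and~\eqref{eq:theta},
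\[
\int\df K_s\,d\lambda_0\le4\delta+\frac{\ent(A(v),A(v'))}{m}\le4\delta+(1+C\eta)\frac{\ent(a_1,a_2)}m .
\]
Splitting the last integral in~\eqref{eq:ent} at $s_0$ and $s_1$ gives
\[
\frac{\ent(a_1,a_2)}m\le S+\frac{s_0}m+\frac{a_1a_2}{ms_1}\le S+W_{s_0}+W_{s_1}.
\]
As $4\delta\le W_{s_0}$, this proves~\eqref{eq:goal}, and with it Proposition~\ref{prop:metric}.\qed

\section{The new cells}\label{sec:cells}

Let $\sigma$ be the largest number of the form $L^{-2}/j$, $j\in\N$, that is at most $\delta'\tau L^{-20}$. Put $\e=\delta'\sigma/L$. Since $D=q^{202}$ and $L^{0.7}=q^{210}$,
\begin{equation}\label{eq:sigma}
\log(1/\sigma)\le CDR+\log(1/\delta')\le R'-2R.
\end{equation}
For $x\in\X$, let $[x]$ be obtained by rounding each coordinate to the nearest multiple of $\e$. For $p\in\cP$, let $V_p$ consist of the image of $p$ and the lattice points $x=[x]$ in all charts over $p$. By Proposition~\ref{prop:metric}(a), $V_p$ has $d'$-diameter at most $L$. The coordinates of a chart point are at most $3L$ in absolute value, so
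\[
|V_p|\le e^{LR}+e^{L^3}(7L/\e)^{Nb}\le\exp(L^{13}R').
\]

Next we attach segments. For each $p$, each pair $y,z\in V_p$ and each $\ell\in\{L,L^{-2}\}$ with $d'(y,z)\le\ell$, attach a separate copy of $[0,\ell]$ with endpoints $y$ and $z$. On each segment choose an independent uniform threshold, and send the points before it to $y$ and those after it to $z$. Extend $d'$ as the expected distance between the images. The extension is an average of pullbacks of $d'$, so it is a semimetric of negative type. On a segment it equals $d'(y,z)|t-t'|/\ell$. Keep only an $\e$-net of each segment that contains both endpoints and has consecutive gaps between $\e/2$ and $\e$. Write $[t]$ for a nearest net point.

Let $V'$ consist of $V$, the sets $V_p$ and these nets, with the semimetric $d'/(\gamma\sigma)$. Write $\iota_j:\R^b\to\X$ for the inclusion of the $j$th block. There are two kinds of new cells, both defined for $\xi\in[-2,2]^b$.

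\begin{itemize}
\item A \emph{chart cell} is a map $\xi\mapsto[x+N\sigma\iota_j\xi]$ with values in one chart, where $x$ is a lattice point of that chart. The $\rho$-distance between its values at $\xi$ and $\xi'$ is within $\delta'\sigma/4$ of $\sigma|\xi-\xi'|$. By Proposition~\ref{prop:metric}(b), it has accuracy $\delta'$ with $A$ the Euclidean norm.
\item A \emph{segment cell} is a map $\xi\mapsto[t_0+\sigma\xi_1]$ into one segment, where $t_0\in\{2\sigma,3\sigma,\dots,\ell-2\sigma\}$. It has accuracy $\delta'$ with $A(v)=\frac{d'(y,z)}{\gamma\ell}|v_1|$.
\end{itemize}

Each old cell $p$ gives at most $N|V_p|+2|V_p|^2L/\sigma$ new cells, so $\cE'\le\cE+L^{14}R'$. Each new cell takes at most $(CNL/\delta')^b$ values, and the diameter of $V'$ is at most $(e^R+CL)/\sigma$. By~\eqref{eq:sigma}, the depth bound $R'$ holds.

\section{Putting things together}\label{sec:finish}

It remains to define the new random probe $\omega'$ and verify~\eqref{eq:B}. We first sample the old probe $\omega=(p,x,\pi)$. With probability $1-\eta$ we then take a \emph{chart probe}, and with probability $\eta$ a \emph{segment probe}, as defined below. Write $\E_{\rm ch}$ and $\E_{\rm seg}$ for expectations over these two distributions given $\omega$, and put $\E_\omega=(1-\eta)\E_{\rm ch}+\eta\E_{\rm seg}$. The definitions will not depend on $f$. To analyze them, fix $f:V'\to[0,1]$ and put
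\[
u=f(\omega),\quad H=H_\omega(f|_V),\quad u'=f(\omega'),\quad H'=\frac\Lambda\sigma\big(|\nabla f(\omega')|+\delta'\osc_{\omega'}f\big).
\]

\subsection*{Chart probes}
Let $\theta\in[-\frac32,\frac32]^L$. A point of $U\theta+N\sigma[-3,3]^{Nb}$ is within distance $\tau/L$ of $U\theta$. By~\eqref{eq:U} it lies in the chart, and its image under $U^*$ is within $\tau$ of $\theta$. This covers all points used below.

Independently choose $O$, a uniform index $j\le N$, a vector $\xi$ with density $\varphi_L$, and $\Xi\in\X$ with density $\varphi_{Nb}$. Put $\theta=x+\xi$ and $z=U\theta+N\sigma(\Xi-\iota_j\Xi_j)$. The chart probe lies in the chart determined by $p$ and $O$. Its cell has center $[z]$ and block $j$, and its base point is $(z_j-[z]_j)/(N\sigma)$. Thus $f(\omega')$ is the average of $f([U\theta+N\sigma\Xi])$ over $\Xi_j$.

Fix $O$ and set $g(\theta)=\E_\Xi f([U\theta+N\sigma\Xi])$. By the chain rule, for every vector $e$,
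\begin{equation}\label{eq:chain}
\partial_eg(\theta)=\frac1\sigma\,\E_{j,\Xi}\big\langle G_jOe,\nabla f(\omega')\big\rangle .
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:parts}
\nabla f(\omega)=\int\nabla g(x+\xi)\varphi_L(\xi)\,d\xi-\int(f\circ p-g)(x+\xi)\nabla\varphi_L(\xi)\,d\xi .
\end{equation}
To bound the last integral, define a random \emph{tie}
\[
(y_4,y_5)=\big(p(x+\xi^*),\ [U(x+\xi^*)+N\sigma\Xi]\big),
\]
where $\xi^*$ has density proportional to $|\nabla\varphi_L|$, and $\xi^*,\Xi,O$ are independent. Proposition~\ref{prop:metric}(a) and~\eqref{eq:cell} give $d'(y_4,y_5)\le L^{-2}$.

Let $e$ be a unit vector in the direction of $\nabla f(\omega)$. It does not depend on $O$. Take the inner product of~\eqref{eq:parts} with $e$, use~\eqref{eq:chain}, and integrate over the event of Lemma~\ref{lem:frame}(ii). We get
\begin{equation}\label{eq:grad}
(1-\eta)|\nabla f(\omega)|\le\frac{1+\eta}\sigma\,\E_{\rm ch}|\nabla f(\omega')|+CL\,\E|f(y_4)-f(y_5)|.
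\end{equation}

\subsection*{Segment probes}
Consider first one segment $[0,\ell]$ from $y$ to $z$. For $t\in[2\sigma,\ell-2\sigma]$, let $\omega_t$ be the probe whose cell has center $t_0$ nearest to $t$ and whose base point is $((t-t_0)/\sigma,0,\dots,0)$. Then $f(\omega_t)=\int f([t+\sigma\xi])\varphi(\xi)\,d\xi$, and its derivative in $t$ has absolute value $|\nabla f(\omega_t)|/\sigma$.

With probability $\frac12$, choose $t$ uniformly. With probability $\frac14$, choose $t=2\sigma$ and let the pair of the probe consist of $y$ and a point with law $\mu_{\omega_t}$. Note that $y$ is in the image of this cell. With probability $\frac14$, do the same at the other end. Since $\ell\delta'/\sigma\ge2$, the variation of $f$ along the segment satisfies
\begin{equation}\label{eq:variation}
|f(y)-f(\omega_{2\sigma})|+\int_{2\sigma}^{\ell-2\sigma}\Big|\frac{d}{dt}f(\omega_t)\Big|\,dt+|f(\omega_{\ell-2\sigma})-f(z)|\le\frac{2\ell}\Lambda\,\E H',
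\end{equation}
where the expectation is over this choice of probe.

Now make four independent choices: a point $y_0$ with law $\mu_\omega$, a point $y_1$ with law $\E_{\rm ch}\mu_{\omega'}$, a pair $(y_2,y_3)$ with law $\pi$, and a tie $(y_4,y_5)$. Consider the segments $y_0y_1$, $y_0y_2$, $y_2y_3$, $y_0y_4$ of length $L$ and the segment $y_4y_5$ of length $L^{-2}$. Their union is connected. The segment probe is obtained by choosing one of the five uniformly and sampling a probe on it as above. Let $\widehat H$ be the expectation of $H'$ given $y_0,\dots,y_5$, so that $\E\widehat H=\E_{\rm seg}H'$.

\subsection*{Transferring the inequality}
By~\eqref{eq:variation},
\[
\Lambda|f(y_4)-f(y_5)|\le10L^{-2}\widehat H,\qquad\Lambda|f(y_2)-f(y_3)|\le10L\widehat H.
\]
Together with~\eqref{eq:grad}, this gives
\begin{equation}\label{eq:T1}
H\le(1+C\eta)\E_{\rm ch}H'+C(L^{-1}+\delta L)\E_{\rm seg}H'\le(1+C\eta)\E_\omega H'.
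\end{equation}

The total variation along the five segments is at most $10L\widehat H/\Lambda\le\eta^4\widehat H$, because $\Lambda\ge1/\delta$. Put $Z=\min\{1,\eta^4\widehat H\}$. Then $|f(y_1)-f(y_0)|\le Z$, and $|u'-f(y_0)|\le Z$ for every probe on the five segments. Let $r\in\{1,2\}$. Since $y_0$ and $y_1$ are independent, Jensen's inequality gives
\[
\E_{\rm ch}|u'-u|^r\le\E|f(y_1)-f(y_0)|^r,\qquad\E|f(y_0)-u|^r\le2^r\,\E|f(y_1)-f(y_0)|^r.
\]
For the second bound, compare $y_0$ with an independent copy of itself, passing through $y_1$. Hence $\E_\omega|u'-u|^r\lesssim\E Z^r$.

Now $Z\le\eta^4\widehat H$, and $Z^2\le\eta^4\min\{\widehat H,\widehat H^2\}\le2\eta^4\Psi(\frac14,\widehat H)$ by~\eqref{eq:psi}. For nonnegative quantities we have $\E_{\rm seg}\le\eta^{-1}\E_\omega$. Using the convexity of $\Psi$, we conclude that
\begin{equation}\label{eq:T2}
\E_\omega|u'-u|\le\eta\,\E_\omega H',\qquad\E_\omega(u'-u)^2\le\eta^2\,\E_\omega\Psi(I(u'),H').
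\end{equation}

Let $\bar a=\E_\omega I(u')$ and $\bar H=(1+C\eta)\E_\omega H'$, with $C$ as in~\eqref{eq:T1}. As $I$ is $1$-Lipschitz on $[0,1]$, we have $I(u)\ge\bar a-\eta\bar H$. For $\bar H>0$, the logarithmic derivative of $\Psi(a,\bar H)$ in $a$ is $-1/\sqrt{a^2+\bar H^2}\ge-1/\bar H$. Therefore
\[
\Psi(I(u),H)\le\Psi(\bar a-\eta\bar H,\bar H)\le e^\eta\Psi(\bar a,\bar H)\le e^\eta\,\E_\omega\Psi\big(I(u'),(1+C\eta)H'\big).
\]
The same conclusion is trivial when $\bar H=0$. Take expectations and apply~\eqref{eq:B} for the old system. By~\eqref{eq:T2} and the triangle inequality in $L_2$,
\[
\Var u'\le(e^{\eta/2}+\eta)^2\,\E\,\Psi\big(I(u'),(1+C\eta)H'\big).
\]
By~\eqref{eq:psi}, the prefactor can be absorbed by enlarging $C$. This is~\eqref{eq:B} for the new system, with $\Lambda'=(1+C\eta)\Lambda/\sigma$.

Finally, $\mu_{\omega'}$ is supported within $d'$-distance $2L$ of every point in the image of $p$, and $d'\ge d$ on $V$. So the new average distance satisfies
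\[
\Delta'\ge\frac{\Delta-4L}{\gamma\sigma}\ge(1-C\eta)\frac\Delta\sigma .
\]
Thus $\Lambda',\Delta'\ge1/\delta'$ and $Q'\ge(1-C\eta)Q$. The entropy and depth were bounded in Section~\ref{sec:cells}. This proves Theorem~\ref{thm:reduce}, and hence Theorems~\ref{thm:system}, \ref{thm:main} and~\ref{thm:gap}.\qed

\section{Concluding remarks}

Theorem~\ref{thm:main} also gives a proof of the $\Omega(\sqrt{\log n})$ gap for general demands that does not use the Heisenberg group. It does not recover the stronger statement in~\cite{NY} about doubling spaces, since those have bounded average distortion. Our constants are very poor, and we have not tried to improve them. The result concerns only the basic SDP, and we make no claim about stronger relaxations.

The absence of a $\log\log n$ correction is worth noting. For embeddings of \emph{Euclidean} metrics into the line, Spalding-Jamieson~\cite{SJ} recently showed that the worst average distortion is $\Theta(\sqrt{\log n/\log\log n})$. Our spaces avoid the cost of a fine net in a high-dimensional Euclidean space: all but a bounded number of the reduction steps add only a small fraction of the total entropy.

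The iteration rests on two features. Inequality~\eqref{eq:B} tensorizes exactly, and Theorem~\ref{thm:reduce} preserves it up to factors whose product converges. Each step refines cells whose dimension is tiny compared with the entropy already accumulated, so any polynomial cost in that dimension is affordable. The same scheme may be useful for other gap constructions that lose logarithms to discretization.

\begin{thebibliography}{99}

\bibitem{ARV} S.~Arora, S.~Rao and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56(2), 2009.

\bibitem{Bob} S.~G. Bobkov. An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25:206--214, 1997.

\bibitem{BH} S.~G. Bobkov and C.~Houdr\'e. Isoperimetric constants for product probability measures. \emph{Ann. Probab.} 25:184--205, 1997.

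\bibitem{CNR} A.~Chang, A.~Naor and K.~Ren. Optimal rounding for Sparsest Cut. In \emph{STOC}, 2025.

\bibitem{CKN} J.~Cheeger, B.~Kleiner and A.~Naor. A $(\log n)^{\Omega(1)}$ integrality gap for the Sparsest Cut SDP. In \emph{FOCS}, 2009. arXiv:0910.2024.

\bibitem{DG} S.~Dasgupta and A.~Gupta. An elementary proof of a theorem of Johnson and Lindenstrauss. \emph{Random Structures Algorithms} 22:60--65, 2003.

\bibitem{DKSV} N.~Devanur, S.~Khot, R.~Saket and N.~Vishnoi. Integrality gaps for sparsest cut and minimum linear arrangement problems. In \emph{STOC}, 2006.

\bibitem{DL} M.~Deza and M.~Laurent. \emph{Geometry of Cuts and Metrics}. Springer, 1997.

\bibitem{Goe} M.~Goemans. Semidefinite programming in combinatorial optimization. \emph{Math. Programming} 79:143--161, 1997.

\bibitem{Jac} D.~Jackson. \emph{The Theory of Approximation}. AMS Colloquium Publications 11, 1930.

\bibitem{KM} D.~Kane and R.~Meka. A PRG for Lipschitz functions of polynomials with applications to Sparsest Cut. In \emph{STOC}, 2013. arXiv:1211.1109.

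\bibitem{KV} S.~Khot and N.~Vishnoi. The Unique Games Conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$. \emph{J. ACM} 62(1), 2015.

\bibitem{Lin} N.~Linial. Finite metric spaces: combinatorics, geometry and algorithms. In \emph{Proc. ICM}, Vol.~III, 2002.

\bibitem{NY} A.~Naor and R.~Young. Vertical perimeter versus horizontal perimeter. \emph{Ann. of Math.} 188:171--279, 2018.

\bibitem{OAI} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{Rab} Y.~Rabinovich. On average distortion of embedding metrics into the line. \emph{Discrete Comput. Geom.} 39:720--733, 2008.

\bibitem{Sch} I.~J. Schoenberg. Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44:522--536, 1938.

\bibitem{SJ} J.~Spalding-Jamieson. Optimal average distortion for non-expansive embeddings of Euclidean metrics into the line. arXiv:2610.41945, 2026.

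\end{thebibliography}

\end{document}
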